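\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Ol}{O(l^{-\infty})}
\newcommand{\Hb}{H^{\rm b}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ran}{Ran}

\title{Classification of gapped Hamiltonians with a unique ground state
on quantum spin chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

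\begin{abstract}
We classify all translation invariant finite range interactions on a quantum
spin chain which have a unique gapped ground state in the bulk. We assume
neither frustration-freeness nor a matrix product structure. We show that
every such interaction has finitely many left and right edge ground states,
and that these two numbers form a complete invariant for the
$C^1$-classification with open boundary conditions. In the bulk, we show that
the gap is stable and that there is only one phase. All paths are translation
invariant, have bounded range, and use no ancillas. This extends two theorems
which Ogata proved for frustration-free classes.
\end{abstract}

\section{Introduction}

Two gapped Hamiltonians are in the same phase if one can be deformed into the
other while the gap stays open. For spin chains with a unique ground state,
the study of matrix product states (MPS) \cite{FNW,CGW,SPC,BN,BO} led to two
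expectations. There should be a single phase in the bulk, and with open
boundary conditions the phases should be labelled by the numbers of left and
right edge states. Ogata \cite{O3} proved both statements for frustration-free
classes, using translation invariant paths of bounded range. Her bulk theorem
covers frustration-free interactions with bounded degeneracy on finite
intervals. Her theorem on open chains covers the MPS Hamiltonians of
$\mathrm{ClassA}'$, the part of the family $\mathrm{ClassA}$ of \cite{O1,O2}
which satisfies a non-degeneracy condition.

Later progress beyond the frustration-free case concerns states. Kapustin,
Sopenko and Yang \cite{KSY} showed that invertible states are trivial after
ancillas are added. De Roeck, Fraas and Carvalho \cite{DFC} then proved that
every gapped ground state of a finite range interaction is the image of a
product state under a quasi-local automorphism. This is the closest earlier
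result known to us, and we use it. The path of Hamiltonians it provides is in
general neither translation invariant nor of finite range. To truncate such a
path one needs stability of the gap, and the stability theorems of
\cite{Y,BHM,MZ,NSY} start from frustration-free models. Local approximations
of ground states by MPS are also known \cite{DB}, but they do not come with a
gapped path.

In this paper, we solve both classification problems for all translation
invariant finite range interactions with a unique gapped ground state. There
are two main steps. First, we show that in one dimension such a Hamiltonian
dominates the \emph{number} of excitations above its ground state
(Section~\ref{sec:coer}). This yields stability of the gap and controls the
edges. Second, we approximate the ground state by translation invariant MPS
whose error is smaller than every inverse power of a bound on their
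correlation length (Section~\ref{sec:mps}). These MPS turn out to be exact
ground states of nearby interactions.

Throughout, the dimension $n\ge2$ of the spin is fixed. We write $\cA_X$ for
the $C^*$-algebra of observables in $X\subset\Z$, and put $\cA=\cA_\Z$,
$\cA_L=\cA_{(-\infty,0]}$, $\cA_R=\cA_{[1,\infty)}$. The local algebra is
$\cA^{\rm loc}$, and $\tau_x$ is the translation. Let $\cJ_m$ be the real
vector space of translation invariant interactions whose terms
$\Phi(X)=\Phi(X)^*$ vanish unless $X$ is a non-empty subset of $m$ consecutive
sites. For $\Phi\in\cJ=\bigcup_m\cJ_m$ we set
\[
(H_\Phi)_\Lambda=\sum_{X\subset\Lambda}\Phi(X),\qquad
h_\Phi=\sum_{\min X=0}\Phi(X),\qquad
\partial\Phi=\sum_{\min X\le0<\max X}\Phi(X).
\]
We abbreviate $S\otimes1+1\otimes T$ by $S\boxplus T$.

\subsection{$\cJ_B$ and its type II-$C^1$-classification}

\begin{defn}
We write $\Phi\in\cJ_B$ if the dynamics of $\Phi\in\cJ$ has exactly one ground
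state $\omega_\Phi$ on $\cA$, and $0$ is a simple isolated eigenvalue of its
GNS Hamiltonian $\Hb_\Phi$. The energy density is
$e(\Phi)=\omega_\Phi(h_\Phi)$.
\end{defn}

Except that the terms need not be positive, this is the class of
\cite[Definition 1.9]{O3}. Indeed, the condition there makes every ground
state pure, and the ground states form a convex set.

For $\Phi\in\cJ_B$, the GNS representation of $\omega_\Phi$ is a tensor
product of irreducible representations of $\cA_L$ and $\cA_R$ on spaces
$\cH_L$ and $\cH_R$ \cite{M2,DFC}. We omit the symbols for these
representations. The operator $\Hb_\Phi-\partial\Phi$ implements the product
of the two half-chain dynamics. Hence
\[
T_\Phi:=\Hb_\Phi-\partial\Phi=H_L\boxplus H_R
\]
for self-adjoint operators $H_L,H_R$, which are bounded below and unique up to
additive constants.

\begin{defn}\label{def:II}
We write $H_{\Phi_0}\simeq_{II}H_{\Phi_1}$ if $\Phi_0$ and $\Phi_1$ are joined
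by a continuous piecewise $C^1$-path $\Phi(t)$ in some $\cJ_m$ with the
following property. There are smooth functions $a\le b$ on $[0,1]$, numbers
$\gamma>0$ and $N_0$, and a sequence $\varepsilon_N\to0$, such that for all
$t$ and all $N\ge N_0$:
\begin{enumerate}
\item the lowest eigenvalue $\lambda(t,N)$ of $(H_{\Phi(t)})_{[1,N]}$ lies in
$[a(t),b(t)]$;
\item the eigenvalues in $[a(t),b(t)]$ are at most
$\lambda(t,N)+\varepsilon_N$, and all others are at least $b(t)+\gamma$.
\end{enumerate}
\end{defn}

The first condition forces the energy density to vanish. This can always be
arranged by subtracting a constant from the one-site term.

\begin{thm}\label{thm:edge}
\begin{enumerate}
\item For every $\Phi\in\cJ_B$, the bottoms of the spectra of $H_L$ and $H_R$
are isolated eigenvalues of finite multiplicities $d_L(\Phi)$ and $d_R(\Phi)$.
Every pair of positive integers occurs.
\item As $N\to\infty$, the lowest $d_L(\Phi)d_R(\Phi)$ eigenvalues of
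$(H_\Phi)_{[1,N]}-Ne(\Phi)$ converge to a common limit. The others eventually
stay a fixed distance above it.
\item Let $\Phi_0,\Phi_1\in\cJ_B$ with $e(\Phi_0)=e(\Phi_1)=0$. Then
$H_{\Phi_0}\simeq_{II}H_{\Phi_1}$ if and only if
\[
d_L(\Phi_0)=d_L(\Phi_1)\quad\text{and}\quad d_R(\Phi_0)=d_R(\Phi_1).
\]
In that case the path can be chosen inside $\cJ_B$.
\end{enumerate}
\end{thm}

\begin{rem}
The interactions given by $\mathrm{ClassA}$ lie in $\cJ_B$
\cite[Section 5]{O3}. For them $d_L=n_0(k_L+1)$ and $d_R=n_0(k_R+1)$, by
\cite[Theorem 1.18 (vi)]{O1} and Lemma~\ref{lem:inv}. So our invariant is that
of \cite[Theorem 1.8]{O3}, and no non-degeneracy condition is needed.

Definition~\ref{def:II} is the spectral condition of
\cite[Definition 1.3]{O3}, but there all interactions are positive. We have to
drop this convention. For a positive interaction
$\lambda(t,kN)\ge k\lambda(t,N)$, so an interval independent of $N$ forces
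frustration-freeness. Adding constants makes our paths positive, and then the
interval moves with $N$. We do not claim that frustration-free endpoints are
joined by a frustration-free path, which \cite{O3} achieves within
$\mathrm{ClassA}'$.
\end{rem}

\subsection{Bulk classification}

\begin{defn}
For $\Phi_0,\Phi_1\in\cJ_B$, we write $H_{\Phi_0}\simeq_BH_{\Phi_1}$ if they
are joined by a continuous path $\Phi(t)$ in some $\cJ_m\cap\cJ_B$ along which
the gap of $\Hb_{\Phi(t)}$ has a positive lower bound.
\end{defn}

\begin{thm}\label{thm:bulk}
\begin{enumerate}
\item For each $m$, the set $\cJ_m\cap\cJ_B$ is open in $\cJ_m$, and the gap
is locally bounded away from zero on it.
\item Any two $\Phi_0,\Phi_1\in\cJ_B$ satisfy $H_{\Phi_0}\simeq_BH_{\Phi_1}$.
The path can be chosen piecewise linear, and positive if $\Phi_0$ and $\Phi_1$
are positive.
\end{enumerate}
\end{thm}

Thus \cite[Theorem 1.12]{O3} holds, with the definitions of that paper, on the
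whole class on which bulk equivalence is defined.

\subsection{Results which we use}

Let $\cJ_{FB}$ be the set of positive $\Phi\in\cJ_B$ for which
$\dim\ker(H_\Phi)_{[1,N]}$ is non-zero and bounded in $N$.

\begin{description}
\item[(R1)] \cite[Theorem 2.1]{DFC} For $\Phi\in\cJ_B$, the state
$\omega_\Phi$ is a pure product state composed with the time-one evolution of
a time-dependent interaction $\Psi_t$, supported on intervals, with
$\|\Psi_t(I)\|\le Ce^{-c|I|}$.
\item[(R2)] \cite[Theorem 6.2.58]{BR} A translation invariant state $\varphi$
is a ground state of $\Phi\in\cJ$ if and only if it minimizes
$\varphi(h_\Phi)$ among translation invariant states.
\item[(R3)] \cite{FNW}, \cite[Theorem 1.18]{O1}, \cite[Section 5]{O3} A
primitive MPS (see Section~\ref{sec:mps}) is pure, and equals $\omega_\Phi$
for some $\Phi\in\cJ_{FB}$.
\item[(R4)] \cite[Theorem 1.12]{O3} Any two elements of $\cJ_{FB}$ are bulk
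equivalent through positive interactions.
\item[(R5)] \cite[Section 2]{BMNS} For $\gamma>0$ there is a bounded real
function $w$, decaying faster than every power, with the following property.
Let $H(s)$ be a $C^1$-path of Hermitian matrices whose lowest eigenvalue is
simple with gap at least $\gamma$. Put
$D(s)=\int w(t)e^{itH(s)}H'(s)e^{-itH(s)}dt$ and solve $U'=iDU$, $U(0)=1$.
Then $U(s)$ maps the ground state of $H(0)$ to that of $H(s)$.
\item[(R6)] \cite[Theorem 5.5]{BMNS} For a path as in
Definition~\ref{def:II}, consider the weak-$*$ limit points on $\cA_R$, as
$N\to\infty$, of states supported in the spectral subspace of
$(H_{\Phi(t)})_{[1,N]}$ for $[a(t),b(t)]$. The sets obtained at $t=0$ and
$t=1$ differ by an automorphism of $\cA_R$. The same holds for $\cA_L$.
\item[(R7)] \cite{U} Let $\xi,\zeta\in\cH_1\otimes\cH_2$ have equal norms,
with $\dim\cH_1<\infty$, and let $\rho_\xi,\rho_\zeta$ be their reduced
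density operators on $\cH_2$. Then
$\|\xi-(u\otimes1)\zeta\|^2\le\|\rho_\xi-\rho_\zeta\|_1$ for some unitary $u$.
\end{description}

\section{Coercive interactions}\label{sec:coer}

In this section, we characterize $\cJ_B$ by an operator inequality, and show
that this inequality survives perturbations.

\subsection{Densities}

Fix a translation invariant pure product state $\omega_0$, and let $\cA$ act
on its GNS space, with cyclic vector $\Omega_0$. Let $q_x\in\cA_{\{x\}}$ be
the projection of rank $n-1$ with $q_x\Omega_0=0$, and put
$Q_X=\sum_{x\in X}q_x$ and $Q=Q_\Z$. Infinite sums are understood as quadratic
forms on $\cD=\cA^{\rm loc}\Omega_0$. Let $E_X:\cA\to\cA_X$ evaluate
$\omega_0$ on the sites outside $X$. These maps are positive contractions with
$E_XE_Y=E_{X\cap Y}$. Set
\[
\|A\|_{k,x}=\|A\|+\sup_{r\ge0}(1+r)^k\|A-E_{[x-r,x+r]}A\|.
\]
Each $E_X$ is a contraction for these norms. The elements for which all of
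them are finite form the Fr\'echet algebra $\cA^\infty$ of almost local
observables, as in \cite{KSY}.

A set of linear maps $\beta$ is \emph{uniformly quasi-local} if for each $k$
there are $k',C$ with $\|\beta(A)\|_{k,x}\le C\|A\|_{k',x}$ for all
$\beta,A,x$. For automorphisms we require this of the inverses too. For a
single map we omit the word ``uniformly''. By (R1), Lemma~\ref{lem:app} and an
on-site rotation, every $\Phi\in\cJ_B$ satisfies
\begin{equation}\label{eq:sre}
\omega_\Phi=\omega_0\circ\alpha\quad\text{for a quasi-local automorphism }\alpha .
\end{equation}

\begin{defn}
A \emph{density} is a family $F=(F_x)_{x\in\Z}$ of self-adjoint elements such
that $\|F\|_k=\sup_x\|F_x\|_{k,x}<\infty$ for all $k$. Its derivation is
$\delta_F(A)=i\sum_x[F_x,A]$. A state $\varphi$ is a ground state of $F$ if
$-i\varphi(A^*\delta_F(A))\ge0$ for all $A\in\cA^{\rm loc}$. It has gap
$\gamma$ if this expression is at least
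$\gamma(\varphi(A^*A)-|\varphi(A)|^2)$.
\end{defn}

A set of densities is bounded if it is bounded in each norm. The two
inequalities above extend to $A\in\cA^\infty$ by continuity, and a ground
state satisfies $\varphi\circ\delta_F=0$. We identify $h=h^*\in\cA^\infty$
with the density $(\tau_xh)_x$. For $h=h_\Phi$ we recover the usual notions of
ground state and gap, because $\cA^{\rm loc}$ is a core for the generator of
the dynamics. For a quasi-local automorphism $\alpha$, the density
$h^\alpha=(\alpha\tau_xh)_x$ has derivation $\alpha\delta_h\alpha^{-1}$.

For a density $F$ and finite intervals $\Lambda$ and $I=[a,b]$, define
\[
H^F_\Lambda=\sum_{x\in\Z}\bigl(E_\Lambda F_x-\omega_0(F_x)\bigr),\qquad
F(I)=H^F_{[a,b]}-H^F_{[a+1,b]}-H^F_{[a,b-1]}+H^F_{[a+1,b-1]},
\]
where $H^F_\emptyset=0$. The term with $x\notin\Lambda$ in the first sum has
norm at most $2\|F\|_k\operatorname{dist}(x,\Lambda)^{-k}$. We have
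$F(I)=\sum_xE_I(1-E_{\{a\}^c})(1-E_{\{b\}^c})F_x$, and one endpoint of $I$ is
at distance at least $(b-a)/2$ from $x$. Therefore
\begin{equation}\label{eq:decay}
\|F(I)\|\le C_k\|F\|_k|I|^{1-k}\quad(k\ge2),\qquad
H^F_\Lambda=\sum_{I\subset\Lambda}F(I).
\end{equation}
Moreover, $E_XF(I)=0$ unless both endpoints of $I$ lie in $X$. For
$A\in\cA_\Lambda$ we have $E_\Lambda\delta_F(A)=i[H^F_\Lambda,A]$. Letting
$\Lambda$ grow gives $\delta_F(A)=i\sum_I[F(I),A]$.

\begin{lem}\label{lem:rel}
There is a constant $C_0$ such that, whenever $\omega_0\circ\delta_F=0$,
\[
\pm F(I)\le\|F(I)\|Q_I,\qquad \sum_I|I|\,\|F(I)\|Q_I\le C_0\|F\|_5Q,\qquad
\pm H^F_\Lambda\le C_0\|F\|_5Q_\Lambda .
\]
The form $H^F=\sum_IF(I)$ then satisfies, for $A\in\cA_\Lambda$,
\[
\ip{A\Omega_0}{H^FA\Omega_0}=\ip{A\Omega_0}{H^F_\Lambda A\Omega_0}
=-i\omega_0(A^*\delta_F(A)).
\]
\end{lem}

\begin{proof}
Since $\omega_0([H^F_\Lambda,A])=0$ for all $A\in\cA_\Lambda$, the vector
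$\Omega_0$ is an eigenvector of $H^F_\Lambda$, with eigenvalue
$\omega_0(H^F_\Lambda)=0$. This gives the last formula. It also gives
$F(I)\Omega_0=0$, so $F(I)$ vanishes on $\ker Q_I$, and the first inequality
follows. A site lies in $j$ intervals of length $j$, so (\ref{eq:decay}) with
$k=5$ gives the other two.
\end{proof}

\begin{defn}
For $c>0$, a density $F$ is \emph{$c$-coercive} if $H^F_\Lambda\ge cQ_\Lambda$
for all finite intervals $\Lambda$. We denote by $\cG$ the set of
$h=h^*\in\cA^\infty$ such that $h^\alpha$ is $c$-coercive for some $c>0$ and
some quasi-local automorphism $\alpha$.
\end{defn}

Coercivity is equivalent to
\begin{equation}\label{eq:coer}
-i\omega_0(A^*\delta_F(A))\ge c\ip{A\Omega_0}{QA\Omega_0},\qquad A\in\cA^{\rm loc}.
\end{equation}
Indeed, either condition implies $\omega_0\circ\delta_F=0$, and then
Lemma~\ref{lem:rel} applies. In particular, membership in $\cG$ depends only
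on $\delta_h$.

\begin{lem}\label{lem:uniq}
If $h^\alpha$ is $c$-coercive, then $\omega_0\circ\alpha$ is the only ground
state of $h$, and it has gap $c$. If $h,h'\in\cG$ have the same ground state,
then the segment between them lies in $\cG$.
\end{lem}

\begin{proof}
Put $F=h^\alpha$. By (\ref{eq:coer}), $\omega_0$ is a ground state of $F$ with
gap $c$. Let $\varphi$ be any ground state of $F$, and let $\Lambda=[-r,r]$.
Write $E_{\Lambda^c}=\sum_iK_i^*(\cdot)K_i$ with $K_i\in\cA_\Lambda$. Summing
the ground state inequalities for the $K_i$ gives
$\sum_I\varphi(E_{\Lambda^c}F(I)-F(I))\ge0$. Intervals in $\Lambda^c$
contribute zero, and those in $\Lambda$ contribute $-\varphi(H^F_\Lambda)$.
Since $E_{\Lambda^c}Q_I\le Q_I$, we obtain
\[
c\,\varphi(Q_\Lambda)\le\varphi(H^F_\Lambda)
\le2{\sum_I}'\|F(I)\|\min\{1,\varphi(Q_I)\},
\]
where the sum runs over intervals meeting both $\Lambda$ and $\Lambda^c$.
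There are at most $2j$ such intervals of length $j$. So the right side is
bounded in $r$, and $\sum_x\varphi(q_x)<\infty$. But then the right side tends
to zero as $r\to\infty$, by dominated convergence. Hence $\varphi(q_x)=0$ for
all $x$, that is, $\varphi=\omega_0$.

For the second claim, $\omega_0$ is a ground state of $F'=(h')^\alpha$, so
$H^{F'}_\Lambda\ge0$. Thus $(1-s)F+sF'$ is $(1-s)c$-coercive for $0\le s<1$.
\end{proof}

\subsection{Coercivity of the elements of $\cJ_B$}

\begin{prop}\label{prop:coer}
Let $\Phi\in\cJ_B$, and let $\alpha$ satisfy (\ref{eq:sre}). Then
$h_\Phi^\alpha$ is coercive. Consequently, $\Phi\in\cJ$ belongs to $\cJ_B$ if
and only if $h_\Phi\in\cG$.
\end{prop}

\begin{proof}
Write $h=h_\Phi$, $\omega=\omega_\Phi$, $F=h^\alpha$, and let $\gamma$ be the
gap. By uniqueness, $\omega$ is translation invariant. The projections
\begin{equation}\label{eq:px}
p_x=\tau_{-x}\alpha^{-1}(q_x),\qquad x\in\Z,
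\end{equation}
therefore satisfy $\omega(p_x)=0$. They form a bounded, hence relatively
compact, subset of $\cA^\infty$.

{\it Step 1.} We claim that for each $K>0$ there is an $l$ such that
$H^F_\Lambda\ge(K/l)Q_\Lambda$ for all intervals of length $l$. Suppose not.
Both operators annihilate $\Omega_0$. So for each $l$ there are an interval
$\Lambda$ of length $l$ and a unit vector $\psi\in\cA_\Lambda\Omega_0$,
orthogonal to $\Omega_0$, with
\begin{equation}\label{eq:bad}
\gamma\le\ip\psi{H^F_\Lambda\psi}<\frac Kl\ip\psi{Q_\Lambda\psi}\le K .
\end{equation}
Let $\varphi_l=l^{-1}\sum_{x\in\Lambda}\ip\psi{\alpha\tau_x(\cdot)\psi}$. The
terms with $x\notin\Lambda$ in $H^F_\Lambda$ have bounded total norm, so
(\ref{eq:bad}) gives $\varphi_l(h)=\omega(h)+O(1/l)$. Every weak-$*$ limit
point of $(\varphi_l)$ is translation invariant, hence a ground state by (R2).
Thus $\varphi_l\to\omega$.

Choose a finite subset of $\{p_x\}$ which is $\gamma/(2K)$-dense in norm, and
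let $p$ be its sum. Then $p_x\le p+\gamma/(2K)$ for all $x$. By
(\ref{eq:bad}),
\[
\frac\gamma K\le\frac1l\sum_{x\in\Lambda}\ip\psi{\alpha\tau_x(p_x)\psi}
\le\varphi_l(p)+\frac\gamma{2K}.
\]
This contradicts $\varphi_l(p)\to\omega(p)=0$.

{\it Step 2.} We sum over all intervals $\Lambda$ of length $l$, as in Knabe's
argument \cite{Kn}. An interval $I$ is contained in $l-\min\{l,|I|-1\}$ of
them. By Step 1 and Lemma~\ref{lem:rel},
\[
lH^F=\sum_{|\Lambda|=l}H^F_\Lambda+\sum_I\min\{l,|I|-1\}F(I)
\ge(K-C_0\|F\|_5)\,Q .
\]
Taking $K>C_0\|F\|_5$ proves coercivity. The converse implication in the last
claim is Lemma~\ref{lem:uniq}.
\end{proof}

\subsection{Stability}

The next proof follows the scheme of \cite{BHM,MZ}, which combines the
spectral flow with a relative bound. Coercivity takes the place of their
assumptions on the unperturbed model.

\begin{prop}\label{prop:stab}
Let $h^\alpha$ be $c$-coercive, and let $h_j=h_j^*\to h$ in $\cA^\infty$. For
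large $j$ there are uniformly quasi-local automorphisms $\alpha_j$ such that
$h_j^{\alpha_j}$ is $c/2$-coercive. In particular, $\cG$ is open in the
self-adjoint part of $\cA^\infty$.
\end{prop}

\begin{proof}
Put $F=h^\alpha$ and $s_j=j^{-1}+\sum_k2^{-k}\min\{1,\|h_j^\alpha-F\|_k\}$.
Then $s_j\to0$ and $h_j^\alpha=F+s_jV^{(j)}$, where the densities $V^{(j)}$
form a bounded set. Let $V$ be one of them and let $\Lambda$ be a finite
interval. All bounds below are uniform in $V$, $\Lambda$ and $s\in[0,1]$.

The matrix $H(s)=H^F_\Lambda+sH^V_\Lambda\in\cA_\Lambda$ is the sum of the
terms of the bounded density
\[
G(s)_x=E_\Lambda(F_x+sV_x)-\omega_0(F_x+sV_x).
\]
Let $g(s)$ be the difference of its two lowest eigenvalues, counted with
multiplicity. Then $g(0)\ge c$. Suppose that $g\ge c/2$ on $[0,s_*]$, and take
$D(s)$ and $U(s)$ from (R5) with $\gamma=c/2$. By Lemma~\ref{lem:app} (3) and
the decay of $w$, the matrix $D(s)$ is again the sum of a bounded density. By
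the same lemma, the automorphisms $\beta_s=U(s)^*(\cdot)U(s)$ are uniformly
quasi-local. Since $\frac d{ds}\beta_s(A)=-\beta_s(i[D(s),A])$,
Lemma~\ref{lem:app} (2) shows that the density
\[
R_x=\beta_s(G(s)_x)-G(0)_x
\]
satisfies $\|R\|_5\le C_1s$, with $C_1$ independent of $s_*$. Its sum is
$\beta_s(H(s))-H(0)$. This has the eigenvector $\Omega_0$, and the eigenvalue
is the lowest eigenvalue $\lambda(s)$ of $H(s)$. So Lemma~\ref{lem:rel}
applies to $R$, and gives
\begin{equation}\label{eq:boot}
\beta_s(H(s))-\lambda(s)\ge(c-C_0C_1s)Q_\Lambda,\qquad s\le s_* .
\end{equation}
Put $s_0=\min\{1,c/(4C_0C_1)\}$. If $s_*\le s_0$, then (\ref{eq:boot}) gives
$g(s_*)\ge3c/4$. Since $g$ is continuous, we may therefore take $s_*=s_0$.

Now let $s=s_j\le s_0$ and $V=V^{(j)}$. By Lemma~\ref{lem:app} (4), $\beta_s$
converges along a sequence $\Lambda\uparrow\Z$ to an automorphism
$\beta^{(j)}$, and these limits are uniformly quasi-local. For
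$A\in\cA_\Lambda$, (\ref{eq:boot}) implies
\[
\sum_x\omega_0\bigl(A^*[\beta_s(G(s)_x),A]\bigr)\ge\frac c2\ip{A\Omega_0}{QA\Omega_0}.
\]
For fixed $A$, dominated convergence allows us to take the limit in $\Lambda$.
We obtain (\ref{eq:coer}) with constant $c/2$ for $h_j^{\alpha_j}$, where
$\alpha_j=\beta^{(j)}\alpha$.
\end{proof}

\section{Approximation by matrix product states}\label{sec:mps}

Let $\cK$ be a finite-dimensional Hilbert space, and let
$V=\sum_\mu\psi_\mu\otimes v_\mu:\cK\to\C^n\otimes\cK$, where $(\psi_\mu)$ is
an orthonormal basis of $\C^n$. Let $V_m:\cK\to(\C^n)^{\otimes m}\otimes\cK$
be the $m$-fold iterate, and put $\cS(X)=\sum_\mu v_\mu Xv_\mu^*$. Suppose
that
\begin{equation}\label{eq:dom}
\lim_{j\to\infty}\lambda^{-j}\cS^j=\Pi,\qquad\Pi(X)=\Tr(fX)\sigma,
\end{equation}
where $\lambda>0$, $f\ge0$, and $\sigma$ is a density matrix with
$\Tr f\sigma=1$. Then $\cS(\sigma)=\lambda\sigma$ and $\cS^*(f)=\lambda f$, so
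\begin{equation}\label{eq:mps}
\omega_V(A)=\lambda^{-m}\Tr\bigl((A\otimes f)V_m\sigma V_m^*\bigr),
\qquad A\in\cA_{[x+1,x+m]},
\end{equation}
defines a translation invariant state. If $f$ and $\sigma$ are invertible,
then $(v_\mu)$ is primitive \cite{SPWC}, and we call $\omega_V$ a
\emph{primitive MPS}. In fact every state (\ref{eq:mps}) is of this kind. The
subspaces $\Ran\sigma$ and $\ker f$ are invariant under all $v_\mu$. Passing
to $\Ran\sigma/(\Ran\sigma\cap\ker f)$ preserves (\ref{eq:dom}) and the state,
and makes $f$ and $\sigma$ invertible.

In this section, we fix $\Phi\in\cJ_B$ and
$\omega=\omega_\Phi=\omega_0\circ\alpha$, and prove the following. The symbol
$\Ol$ denotes a quantity which is $O(l^{-k})$ for every $k$.

\begin{prop}\label{prop:mps}
For all large $l$ there is a primitive MPS $\omega_l$ such that
\begin{enumerate}
\item $\|(\omega_l-\omega)|_{\cA_{[-l,l]}}\|=\Ol$;
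\item for $r\ge l^8$, $A\in\cA_{[-r,r]}$ and $B\in\cA_{[-2r,2r]^c}$,
\[
|\omega_l(AB)-\omega_l(A)\omega_l(B)|\le e^{-\sqrt r}\|A\|\|B\| .
\]
\end{enumerate}
\end{prop}

\subsection{The auxiliary space}

We start from the description of $\omega$ as an MPS with infinite-dimensional
auxiliary space, as in \cite{M1}. Let $\Omega\in\cH_L\otimes\cH_R$ be the GNS
vector, and $\rho$ its reduced density operator on $\cH_R$. Splitting off the
first site of $\cH_R$ leaves an irreducible representation of
$\cA_{[2,\infty)}$. It is equivalent to the translate of the representation on
$\cH_R$, because $\omega$ is normal in both. So there is a unitary
$W:\cH_R\to\C^n\otimes\cH_R$ with
\[
WA\tau_1(B)W^*=A\otimes B,\qquad A\in\cA_{\{1\}},\ B\in\cA_R .
\]
Let $W_m$ be its iterates, and put $\cT(X)=\Tr_{\C^n}WXW^*$ for $X$ of trace
class. Then $\Tr\cT(X)B=\Tr X\tau_1(B)$ and $\cT(\rho)=\rho$.

\begin{lem}\label{lem:P}
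For large $l$ there is a projection $P$ on $\cH_R$ of rank at most $Cn^{2l}$
such that $\Tr\rho(1-P)=\Ol$, and $\|\cT^{2l}(\chi)-\rho\|_1=\Ol$ uniformly in
the density matrices $\chi$ on $\Ran P$.
\end{lem}

\begin{proof}
Let $Z$ be the strong limit on $\cH_L\otimes\cH_R$ of the decreasing
projections $\prod_{l<y\le y'}\alpha^{-1}(1-q_y)$. Then $Z\Omega=\Omega$.
Applying $E_{[1,\infty)}$ to each factor changes these products by
$\sum_{y>l}O(y^{-\infty})$. The real part of a weak limit point of the new
products lies in $1\otimes B(\cH_R)$, at distance $\Ol$ from $Z$. Let
$1\otimes P$ be its spectral projection for $(1/2,\infty)$. Then
$\|Z-1\otimes P\|=\Ol$, and hence $\Tr\rho(1-P)=\Ol$.

Let $B\in\cA_{(2l,\infty)}$ with $\|B\|\le1$. For a unitary $u$ at a site
$y\le l$,
\[
\|[u,\alpha(B)]\|=\|[\alpha^{-1}(u),B]\|=O((2l-y)^{-\infty}).
\]
Averaging successively over the unitaries at $y=l,l-1,\dots$ shows that
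$\alpha(B)$ is within $\Ol$ of some $B'\in\cA_{(l,\infty)}$. Since
$Z\alpha^{-1}(B')Z=\omega_0(B')Z$, we get $\|PBP-\omega(B)P\|=\Ol$, uniformly
in $B$. By Kaplansky's density theorem, this is the claim on $\cT^{2l}$.

Finally, fix a finite rank projection $P_0$ with $\Tr\rho P_0>1/2$. For large
$l$, the map $(1\otimes P_0)W_{2l}$ is injective on $\Ran P$ by what we just
proved. This bounds the rank.
\end{proof}

\subsection{The truncated transfer operator}

Put $\cK=\Ran P$ and $V=(1\otimes P)W|_\cK$, so that $\cS(X)=P\cT(X)P$. This
map need not be close to $\cT$ on all of $B(\cK)$. We use instead that a state
either loses mass under $\cS$ or follows $\cT$. Norms of maps refer to the
trace norm, and constants do not depend on $l$.

\begin{lem}\label{lem:S}
Let $M=(2l)^3$. For large $l$, (\ref{eq:dom}) holds with
\[
\lambda^M=1+\Ol,\qquad\|f\|=1+\Ol,\qquad\|\sigma-\rho\|_1=\Ol,
\]
and $\|\lambda^{-j}\cS^j-\Pi\|\le C2^{-j/M}$ for all $j\ge0$.
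\end{lem}

\begin{proof}
For $X\ge0$ with $\Tr X\le1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:gentle}
\|X-PXP\|_1\le2(\Tr X(1-P))^{1/2}.
\end{equation}
So $\rho'=P\rho P/\Tr\rho P$ satisfies $\|\rho'-\rho\|_1=\Ol$ and
$\|\cS(\rho')-\rho'\|_1=\Ol$. As $\cS$ is a contraction,
\begin{equation}\label{eq:almost}
\max_{j\le M}\|\cS^j(\rho')-\rho'\|_1=\Ol .
\end{equation}
Let $\chi$ be a density matrix on $\cK$. Put
$d_j=\Tr\cS^j(\chi)-\Tr\cS^{j+1}(\chi)$ and $d=\sum_{j<2l}d_j$. Telescoping
and (\ref{eq:gentle}) give
\[
\|\cT^{2l}(\chi)-\cS^{2l}(\chi)\|_1\le2\sum_{j<2l}\sqrt{d_j}\le2\sqrt{2ld}.
\]
If $d\le1/(128l)$, then $\|\cS^{2l}(\chi)-\rho'\|_1\le1/2$ by
Lemma~\ref{lem:P}. Otherwise $\|\cS^{2l}(\chi)\|_1=1-d\le1-1/(128l)$. We apply
this to the positive and negative parts of a Hermitian $X$, and obtain
\[
\cS^{2l}(X)=t\rho'+X',\qquad|t|\le\|X\|_1,\qquad
\|X'\|_1\le\Bigl(1-\frac1{128l}\Bigr)\|X\|_1,
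\]
with $X'$ Hermitian. Iterate this $(2l)^2$ times. The last remainder has norm
at most $e^{-l/32}\|X\|_1$. By (\ref{eq:almost}), $\cS^M(X)$ is thus within
$\Ol\|X\|_1$ of a multiple of $\rho'$. Taking the trace identifies the
multiple, so
\[
\|\cS^M-\Pi_0\|=\Ol,\qquad\Pi_0(X):=\frac{\Tr\cS^M(X)}{\Tr\cS^M(\rho')}\,\rho'.
\]
The map $\Pi_0$ is an idempotent of rank one and norm $1+\Ol$. Its resolvent
$(z-1)^{-1}\Pi_0+z^{-1}(1-\Pi_0)$ is bounded on $|z-1|=1/2$, independently of
$\dim\cK$. Hence the Riesz projection $\Pi$ of $\cS^M$ for this circle has
rank one, and $\|\Pi-\Pi_0\|=\Ol$. The corresponding eigenvalue is $1+\Ol$,
and $\|\cS^M(1-\Pi)\|=\Ol$.

The spectral radius $\lambda$ of the positive map $\cS$ is an eigenvalue, so
the eigenvalue just found is $\lambda^M$. The bound on
$\lambda^{-j}\cS^j-\Pi$ follows. In particular $\Pi$ is positive, so it has
the form (\ref{eq:dom}), with $\|f\|=\|\Pi\|=1+\Ol$. Finally,
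$\Pi(\rho')=\Tr(f\rho')\sigma$ is within $\Ol$ of $\rho'$. Taking traces gives
$\Tr f\rho'=1+\Ol$, and hence the claim on $\sigma$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:mps}}

Let $\omega_l=\omega_V$. For the first claim, take $m=2l+1$ and $\|A\|\le1$ in
(\ref{eq:mps}). Replacing $f$ by the scalar $\|f\|$ changes the value by at
most $\Tr(\|f\|-f)\sigma=\|f\|-1$. By Lemma~\ref{lem:S}, therefore,
\[
\omega_l(A)=\Tr\bigl((A\otimes1)V_mP\rho PV_m^*\bigr)+\Ol .
\]
Removing the projections one at a time, we get in Hilbert--Schmidt norm
\[
\|(V_mP-W_m)\rho^{1/2}\|_2\le\sum_{j=0}^m\|(1\otimes(1-P))W_j\rho^{1/2}\|_2
=(m+1)(\Tr\rho(1-P))^{1/2}.
\]
Since $\omega(A)=\Tr((A\otimes1)W_m\rho W_m^*)$, the first claim follows.

For the second claim, we may assume that $B$ is local. Evaluate
(\ref{eq:mps}) for $AB$ from left to right. Each of the two intervals of
length $r$ which separate $A$ from $B$ contributes the map
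$\lambda^{-r}\cS^r$, tensored with the identity on the sites to the left of
$-2r$. If we replace both maps by $\Pi$, the value becomes
$\omega_l(A)\tilde\omega(B)$. Here $\tilde\omega$ is the product of the
restrictions of $\omega_l$ to the two components of $[-2r,2r]^c$.

Tensoring with an identity increases the norm of a map on $B(\cK)$ by a factor
of at most $(\dim\cK)^2$. The other factors in the expression are bounded by
constants and by $\|A\|$ and $\|B\|$, since
$\lambda^{-j}\|V_j\|^2=\|\lambda^{-j}(\cS^*)^j(1)\|\le C$ for all $j$. Thus
\[
|\omega_l(AB)-\omega_l(A)\tilde\omega(B)|\le Cn^{4l}2^{-r/M}\|A\|\|B\| .
\]
The case $A=1$ allows us to replace $\tilde\omega(B)$ by $\omega_l(B)$. For
$r\ge l^8$ we have $r/M\ge l\sqrt r/8$, and the claim follows for large $l$.
\qed

\section{Bulk classification}

In this section, we prove Theorem~\ref{thm:bulk}. We keep $\Phi$, $\omega$,
$\alpha$ and $\omega_l$ from Section~\ref{sec:mps}.

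\subsection{Almost local parent interactions}

\begin{lem}\label{lem:pos}
There are finitely many $a_i\in\cA^\infty$ with $\omega(a_i^*a_i)=0$ such that
$p=\sum_ia_i^*a_i$ belongs to $\cG$ and has ground state $\omega$.
\end{lem}

\begin{proof}
The projections (\ref{eq:px}) are relatively compact in $\cA^\infty$, and
$\alpha\tau_x(p_x)=q_x$. So we can choose finitely many of them, called $a_i$,
and indices $i(x)$, such that the density $F_x=\alpha\tau_x(a_{i(x)})$
satisfies $\|F-q\|_5\le1/(2C_0)$. Each $F_x$ is a projection with
$\omega_0(F_x)=0$, so it annihilates $\Omega_0$. Lemma~\ref{lem:rel} for $F-q$
gives $H^F_\Lambda\ge Q_\Lambda/2$. Since $\alpha\tau_x(p)\ge F_x$ and
$\omega_0(\alpha\tau_x(p))=0$, the density $p^\alpha$ is $1/2$-coercive as
well.
\end{proof}

Next we correct the $a_i$ so that they annihilate the MPS exactly. The
repeated use of (R7) on growing intervals is in the spirit of \cite{KSY}.

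\begin{lem}\label{lem:corr}
Let $a\in\cA^\infty$ with $\omega(a^*a)=0$. There are $a^{(l)}\in\cA^\infty$
with $\omega_l(a^{(l)*}a^{(l)})=0$ such that $a^{(l)}\to a$ in $\cA^\infty$.
\end{lem}

\begin{proof}
Let $\Omega_l$ be the GNS vector of $\omega_l$. Put $r_j=2^jl^8$ and
$E_j=E_{[-r_j,r_j]}$ for $j\ge0$. We construct
$b_j\in\cA_{[-r_{j+1},r_{j+1}]}$ recursively. Set
\[
c_j=E_ja-\sum_{i<j}b_i\in\cA_{[-r_j,r_j]}.
\]
By Proposition~\ref{prop:mps} (2), the functionals which the vectors
$c_j\Omega_l$ and $\|c_j\Omega_l\|\Omega_l$ define on $\cA_{[-2r_j,2r_j]^c}$
differ by at most $e^{-\sqrt{r_j}}\|c_j\|^2$. Since $\omega_l$ is pure, this
algebra generates the commutant of $\cA_{[-2r_j,2r_j]}$. So (R7) gives a
unitary $u_j\in\cA_{[-2r_j,2r_j]}$ such that $b_j=\|c_j\Omega_l\|u_j$
satisfies
\[
\|(c_j-b_j)\Omega_l\|\le e^{-\sqrt{r_j}/2}\|c_j\| .
\]
We have $c_{j+1}=c_j-b_j+(E_{j+1}-E_j)a$. Hence
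$\|c_{j+1}\|\le2\|c_j\|+2\|a\|$, so $\|c_j\|\le3\cdot2^j\|a\|$, and
\[
\|b_{j+1}\|=\|c_{j+1}\Omega_l\|
\le3r_je^{-\sqrt{r_j}/2}\|a\|+\|(E_{j+1}-E_j)a\|=O(r_j^{-\infty}).
\]
Also $\|b_0\|=\|(E_0a)\Omega_l\|=\Ol$, as we see by approximating $a$ by
$E_{[-l,l]}a$ and using Proposition~\ref{prop:mps} (1). Since
$\|b_j\|_{k,0}\le3(1+2r_j)^k\|b_j\|$, we obtain $\sum_j\|b_j\|_{k,0}=\Ol$ for
each $k$. Put $a^{(l)}=a-\sum_jb_j$. Then
$a^{(l)}\Omega_l=\lim_jc_j\Omega_l=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bulk}}

The first part follows from Propositions~\ref{prop:coer} and \ref{prop:stab}
and Lemma~\ref{lem:uniq}. By compactness, it implies that the gap has a
positive lower bound along every continuous path in $\cJ_m\cap\cJ_B$. It also
implies that such a path can be replaced by an inscribed polygon. In view of
(R4), it remains to connect a given $\Phi\in\cJ_B$ to an element of
$\cJ_{FB}$.

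Apply Lemma~\ref{lem:corr} to the $a_i$ of Lemma~\ref{lem:pos}, and set
$p^{(l)}=\sum_ia_i^{(l)*}a_i^{(l)}$. Then $p^{(l)}\to p$. As $\cG$ is open, we
can fix $l$ so large that the segment from $p$ to $p^{(l)}$ lies in $\cG$. All
translates of $p^{(l)}$ are positive and annihilate $\Omega_l$, so $\omega_l$
is a ground state of $p^{(l)}$. By (R3), it is also the ground state of some
$\Phi'\in\cJ_{FB}$. Lemma~\ref{lem:uniq} now shows that the polygon with
successive vertices
\[
h_\Phi,\qquad p,\qquad p^{(l)},\qquad h_{\Phi'}
\]
lies in $\cG$. It is compact, and $E_{[-r,r]}$ converges to the identity
uniformly on it. So for large $r$ its image under $E_{[-r,r]}$ is a polygon in
$\cG$ with the same endpoints.

Define positive interactions $\Psi$ and $\Psi'$ by placing
$\tau_xE_{[-r,r]}p$ and $\tau_xE_{[-r,r]}p^{(l)}$, respectively, on
$[x-r,x+r]$. The polygon with vertices $\Phi,\Psi,\Psi',\Phi'$ generates the
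same derivations as the truncated polygon. Hence it lies in $\cJ_m\cap\cJ_B$
for some $m$. It is positive if $\Phi$ is. \qed

\section{Type II-$C^1$-classification of $\cJ_B$}

In this section, we prove Theorem~\ref{thm:edge}. We first determine the
low-lying spectrum of long open chains. We then add boundary terms to the path
of Theorem~\ref{thm:bulk}.

Boundary terms can be realized by translation invariant interactions. For
$B=B^*\in\cA_{[1,k]}$ and every $x$, add $\tau_xB$ to $\Phi([x+1,x+k])$ and
subtract it from $\Phi([x,x+k])$. For $A=A^*\in\cA_{[1-k,0]}$, add $\tau_xA$
to $\Phi([x+1-k,x])$ and subtract it from $\Phi([x+1-k,x+1])$. Call the result
$\Phi[A,B]$. It has the same dynamics and energy density as $\Phi$, and
\[
T_{\Phi[A,B]}=(H_L+A)\boxplus(H_R+B),\qquad
(H_{\Phi[A,B]})_{[1,N]}=(H_\Phi)_{[1,N]}+B+\tau_NA
\]
for $N\ge k$. None of these objects changes along the segment between two
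choices of $k$, so we suppress $k$.

\subsection{The low-lying spectrum}

For an operator or form $T$ which is bounded below, let
$\mu_1(T)\le\mu_2(T)\le\cdots$ be its min-max values, and put
\[
\nu_k^c(T)=\min\{\mu_k(T),\mu_1(T)+c\}.
\]
To obtain $\nu_k^c(S\boxplus T)$, take the $k$-th smallest of the sums
$\nu_i^c(S)+\nu_j^c(T)$ with $i,j\le k$, and cap it at
$\mu_1(S)+\mu_1(T)+c$. It is thus a Lipschitz function of these numbers.

Suppose that $F=h_\Phi^\alpha$ is coercive. Then $\alpha$ realizes the GNS
representation of $\omega_\Phi$ on the GNS space of $\omega_0$. The space
$\cD$ is a core for $\Hb_\Phi$, because $\alpha^{-1}(\cA^{\rm loc})$ is dense
in $\cA^\infty$. By Lemma~\ref{lem:rel}, for local $B=B^*$,
\begin{equation}\label{eq:frame}
\mu_k(\Hb_\Phi+B)=\mu_k(H^F+\alpha(B)).
\end{equation}

\begin{lem}\label{lem:loc}
Let $F$ range over a bounded set of $c$-coercive densities, and let $X$ and
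$\tau_{-N}Y$ range over a bounded set of self-adjoint elements of
$\cA^\infty$. Put $T=H^F+X+Y$, and define the matrices
\[
X_r=H^F_{[-r,r]}+E_{[-r,r]}X,\qquad Y_r=H^F_{[N-r,N+r]}+E_{[N-r,N+r]}Y .
\]
\begin{enumerate}
\item For each $k$, $\nu_k^c(T)-\nu_k^c(X_r\boxplus Y_r)\to0$ as $r\to\infty$,
uniformly in $F,X,Y$ and $N\ge4r$.
\item If $Y=0$, then $\lim_k\mu_k(T)\ge\mu_1(T)+c$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $J_r=[-r,r]\cup[N-r,N+r]$. All errors $o(1)$ below refer to $r\to\infty$
and are uniform. The compression of $T$ to $\cA_{J_r}\Omega_0$ is
$X_r\boxplus Y_r+o(1)$. Indeed, the difference comes from the tails of $X$ and
$Y$, and from the $(2r+1)^2$ terms $F(I)$ with one endpoint in each component
of $J_r$, for which $|I|>2r$. Hence
$\mu_k(T)\le\mu_k(X_r\boxplus Y_r)+o(1)$.

For the opposite bound, let $r/2\le s\le r$. Let $M_s$ be the sum of
$\|F(I)\|Q_I$ over the intervals meeting both $J_s$ and $J_s^c$. By
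Lemma~\ref{lem:rel} and coercivity on the components of $J_s^c$,
\begin{equation}\label{eq:cut}
T\ge X_s+Y_s+cQ_{J_s^c}-M_s-o(1).
\end{equation}
An interval $I$ occurs for at most $4|I|$ values of $s$. Thus
\begin{equation}\label{eq:avg}
\sum_sM_s\le4C_0\|F\|_5Q\le C(T+\|X\|+\|Y\|).
\end{equation}
Choose a $k$-dimensional subspace of $\cD$ on which $T\le\mu_k(T)+1/r$.
Compression to a fixed interval shows that $\mu_k(T)$ is bounded by a constant
depending on $k$. Take the trace of (\ref{eq:avg}) over the subspace. Since
each $M_s$ is positive, there is an $s$ for which $M_s\le C_k/r$ on it. Now
(\ref{eq:cut}) gives
\[
\mu_k(T)+o(1)\ge\mu_k(X_s\boxplus Y_s\boxplus cQ_{J_s^c})
\ge\nu_k^c(X_s\boxplus Y_s)\ge\nu_k^c(X_r\boxplus Y_r).
\]
The last step holds because $X_s$ and $Y_s$ are compressions of $X_r$ and
$Y_r$. Together with the case $k=1$, this proves (1).

If $Y=0$, take $N=4r$. Then $X_s\ge\mu_1(T)$ and $Y_s\ge0$. Averaging
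(\ref{eq:cut}) over $s$ and using (\ref{eq:avg}), we get
\[
(1+C'/r)T\ge\mu_1(T)+cQ_{J_r^c}-o(1).
\]
We have $Q_{J_r^c}\ge1$ on the orthogonal complement of the finite-dimensional
space $\cA_{J_r}\Omega_0$. Letting $k\to\infty$ and then $r\to\infty$ proves
(2).
\end{proof}

By (2) and (\ref{eq:frame}), the spectrum of $T_\Phi=H_L\boxplus H_R$ is
discrete near its bottom for every $\Phi\in\cJ_B$. So the same is true of
$H_L$ and $H_R$, and $d_L(\Phi)$, $d_R(\Phi)$ are well defined. By
irreducibility, the compressions of local observables to the lowest eigenspace
of $H_R$ exhaust all matrices on that space, and likewise for $H_L$. First
order perturbation theory then gives
\begin{equation}\label{eq:simple}
d_L(\Phi[A,B])=d_R(\Phi[A,B])=1\quad\text{for suitable local }A,B .
\end{equation}

\begin{lem}\label{lem:conv}
Let $\Phi_j\to\Phi$ in $\cJ_m\cap\cJ_B$, and let $N_j\to\infty$. There is a
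$g>0$ such that, for all $k$,
\[
\nu_k^g(T_{\Phi_j})\to\nu_k^g(T_\Phi),\qquad
\nu_k^g\bigl((H_{\Phi_j})_{[1,N_j]}-N_je(\Phi_j)\bigr)\to\nu_k^g(T_\Phi).
\]
\end{lem}

\begin{proof}
Write $H_j=\Hb_{\Phi_j}$. By Proposition~\ref{prop:stab}, for large $j$ the
densities $h_{\Phi_j}^{\alpha_j}$ are $c$-coercive, with one $c>0$ and
uniformly quasi-local $\alpha_j$. Let $B_j\to B$ and $B_j'\to B'$ be
self-adjoint elements of a fixed local algebra. We claim that
\begin{gather}
\nu_k^c(H_j+B_j)\to\nu_k^c(\Hb_\Phi+B),\label{eq:one}\\
\nu_k^c(H_j+B_j+\tau_{N_j}B_j')
-\nu_k^c\bigl((H_j+B_j)\boxplus(H_j+B_j')\bigr)\to0.\label{eq:two}
\end{gather}
If $Y=0$ in Lemma~\ref{lem:loc}, then $\nu_k^c(X_r\boxplus Y_r)=\nu_k^c(X_r)$,
and similarly if $X=0$. Every subsequence has a further subsequence along
which $\alpha_j$ converges to a quasi-local $\alpha_\infty$, by
Lemma~\ref{lem:app} (4). Then $h_\Phi^{\alpha_\infty}$ is $c$-coercive, and
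for fixed $r$ the matrices $X_r$ built from $X=\alpha_j(B_j)$ converge. So
(\ref{eq:one}) follows from (\ref{eq:frame}) and Lemma~\ref{lem:loc} (1). For
(\ref{eq:two}), apply that lemma to $X=\alpha_j(B_j)$ and
$Y=\alpha_j(\tau_{N_j}B_j')$, first together and then separately. Note that
$H_j+\tau_{N_j}B_j'$ is unitarily equivalent to $H_j+B_j'$.

Taking $B_j=-\partial\Phi_j$ in (\ref{eq:one}) gives the first assertion for
every $g\le c$. For the second, let $N\ge m$, and use $1\otimes W_N$ to
identify the GNS space with $\cH_L\otimes(\C^n)^{\otimes N}\otimes\cH_R$. Then
\begin{equation}\label{eq:three}
\Hb_\Phi-\partial\Phi-\tau_N\partial\Phi
=H_L\boxplus\bigl((H_\Phi)_{[1,N]}-Ne(\Phi)\bigr)\boxplus H_R .
\end{equation}
Indeed, both sides implement the same dynamics in an irreducible
representation, so they differ by a constant. Both have expectation
$-2\omega_\Phi(\partial\Phi)$ in $\Omega$, because
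$(H_\Phi)_{[1,N]}+\tau_N\partial\Phi=\sum_{x=1}^N\tau_xh_\Phi$.

Now choose $A,B$ as in (\ref{eq:simple}), and put $O_j=T_{\Phi_j[A,B]}$. By
(\ref{eq:one}), there is a $g\in(0,c]$ with $\mu_2(O_j)\ge\mu_1(O_j)+g$ for
large $j$. Take $B_j=A-\partial\Phi_j$ and $B_j'=B-\partial\Phi_j$ in
(\ref{eq:two}). By (\ref{eq:three}) for $\Phi_j$, the two operators there are
unitarily equivalent to
\[
O_j\boxplus\bigl((H_{\Phi_j})_{[1,N_j]}-N_je(\Phi_j)\bigr)
\qquad\text{and}\qquad O_j\boxplus T_{\Phi_j}.
\]
Since $\nu_k^g(O_j\boxplus S)=\mu_1(O_j)+\nu_k^g(S)$ for every $S$, the second
assertion follows from the first.
\end{proof}

For a constant sequence $\Phi_j$, this lemma is Theorem~\ref{thm:edge} (2).

\begin{lem}\label{lem:inv}
Let $\Phi\in\cJ_B$. Let $\mathfrak S_R$ be the set of weak-$*$ limit points on
$\cA_R$ of states supported on the span of the lowest $d_Ld_R$ eigenvectors of
$(H_\Phi)_{[1,N]}$. Then the linear span of $\mathfrak S_R$ has dimension
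$d_R(\Phi)^2$. The analogous statement holds for $\cA_L$.
\end{lem}

\begin{proof}
Let $B\in\cA_R$ be local and self-adjoint. Let $B_N$ be its compression to the
span of those eigenvectors, and $B_\infty$ its compression to the lowest
eigenspace of $H_R$. By Theorem~\ref{thm:edge} (2) and perturbation theory,
for small $s>0$ and $N\to\infty$,
\begin{align*}
\mu_1\bigl((H_\Phi)_{[1,N]}+sB\bigr)-Ne(\Phi)&=\mu_1(T_\Phi)+s\mu_1(B_N)+O(s^2)+o(1),\\
\mu_1(T_\Phi+sB)&=\mu_1(T_\Phi)+s\mu_1(B_\infty)+O(s^2),
\end{align*}
where $O(s^2)$ is uniform in $N$. Lemma~\ref{lem:conv} for $\Phi[0,sB]$ says
that the first left side converges to the second. Hence
$\mu_1(B_N)\to\mu_1(B_\infty)$, and so
$\min_{\varphi\in\mathfrak S_R}\varphi(B)=\mu_1(B_\infty)$. Using $\pm B$, we
see that $\mathfrak S_R$ annihilates $B$ exactly when $B_\infty=0$. This
condition has codimension $d_R^2$.
\end{proof}

\subsection{Paths of boundary terms}

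\begin{lem}\label{lem:bd}
Let $\Phi\in\cJ_B$, and let $B_0,B_1\in\cA_R$ be local and self-adjoint.
Suppose that the lowest eigenvalues of $H_R+B_0$ and $H_R+B_1$ both have
multiplicity $d$. Then $B_0$ and $B_1$ are joined by a continuous piecewise
smooth path of self-adjoint elements of some $\cA_{[1,k]}$ along which the
multiplicity is $d$. The same holds for $H_L$.
\end{lem}

\begin{proof}
Let $\mathcal M$ be the set of self-adjoint $B\in\cA_R$, not necessarily
local, for which $\mu_1(H_R+B)$ is an isolated eigenvalue of multiplicity $d$.

{\it Step 1.} We join $B_0$ to $B_1$ by a norm continuous path in
$\mathcal M$. After adding scalars, $H_i=H_R+B_i$ has lowest eigenvalue $0$.
Let $K_i=\ker H_i$. By Kadison's transitivity theorem, some unitary
$u\in\cA_R$ maps $K_0$ onto $K_1$. Let $\delta$ be the generator of the
dynamics of $\cA_R$ implemented by $H_0$. Its domain $D(\delta)$ is a Banach
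$*$-algebra in the graph norm, and is closed under holomorphic functional
calculus. The cocycle $e^{itH_1}e^{-itH_0}$ is a $C^1$-function with values in
$\cA_R$. So for small $\eta>0$,
\[
y=\frac1\eta\int_0^\eta e^{itH_1}ue^{-itH_0}\,dt
\]
is an invertible element of $D(\delta)$. We have $y=u$ on $K_0$ and $y^*=u^*$
on $K_1$. Hence the unitary $v=y(y^*y)^{-1/2}\in D(\delta)$ maps $K_0$ onto
$K_1$.

Choose a local unitary $u'$ with $\|v-u'\|<1$. Go from $1$ to $u'$ through
unitaries of the same local algebra, and then to $v$ along the segment. Taking
polar parts gives a path of unitaries $v_t$ from $1$ to $v$ which is
continuous in $D(\delta)$. Then $v_tH_0v_t^*=H_0-iv_t\delta(v_t^*)$ defines a
continuous path in $\mathcal M$. Finally, $vH_0v^*$ and $H_1$ both vanish on
$K_1$ and have positive lower bounds on $K_1^\perp$. So the segment between
them also gives a path in $\mathcal M$.

{\it Step 2.} Fix $B_*\in\mathcal M$, with lowest eigenspace $K$. For $B$ near
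$B_*$, the Riesz projection of $H_R+B$ for its lowest $d$ eigenvalues depends
smoothly on $B$. Identify its range with $K$ by a smooth family of unitaries
equal to $1$ at $B_*$. Let $\theta(B)$ be the traceless part of the resulting
matrix of $H_R+B$. Then $\theta(B)=0$ if and only if $B\in\mathcal M$. The
derivative of $\theta$ at $B_*$ sends $Z$ to the traceless part of its
compression to $K$. It maps some space $\mathcal Z$ of local self-adjoint
elements bijectively onto the traceless Hermitian matrices.

The implicit function theorem gives an open ball $\mathcal U$ around $B_*$ and
a smooth map $z:\mathcal U\to\mathcal Z$ such that $B+z(B)\in\mathcal M$, with
$z=0$ on $\mathcal U\cap\mathcal M$. The map $B\mapsto B+z(B)$ preserves
locality. So local elements are dense in $\mathcal M$. Moreover, any two local
elements of $\mathcal U\cap\mathcal M$ are joined in the required way by the
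image of the segment between them.

Cover the path of Step 1 by a finite chain of such balls, with consecutive
balls sharing a point of $\mathcal M$. Choose these common points to be local,
and concatenate the paths between them.
\end{proof}

\subsection{Proof of Theorem \ref{thm:edge}}

It remains to prove (3), and that all pairs occur. Suppose that
$H_{\Phi_0}\simeq_{II}H_{\Phi_1}$. By (2), for $t=0,1$ and large $N$, the
interval $[a(t),b(t)]$ contains exactly the lowest $d_L(\Phi_t)d_R(\Phi_t)$
eigenvalues. Hence (R6) and Lemma~\ref{lem:inv} show that the edge
degeneracies agree.

Conversely, let $\Phi_0$ and $\Phi_1$ have the same degeneracies $(d_L,d_R)$.

{\it Step 1.} Take the path $\Phi(t)$ of Theorem~\ref{thm:bulk}. For each
$t_0$, choose $A,B$ as in (\ref{eq:simple}). By Lemma~\ref{lem:conv},
$\Phi(t)[A,B]$ has degeneracies $(1,1)$ for all $t$ near $t_0$. Divide $[0,1]$
into finitely many closed intervals, on each of which one pair $A,B$ works. At
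each division point, change $A$ and then $B$ by Lemma~\ref{lem:bd}. We obtain
a continuous piecewise smooth path $\Psi(t)$ in some $\cJ_m\cap\cJ_B$, with
degeneracies $(1,1)$. Its endpoints differ from $\Phi_0$ and $\Phi_1$ by
boundary terms.

{\it Step 2.} We create the degeneracies by decoupling spins at the edges.
Take $k$ with $n^k\ge\max\{d_L,d_R\}$. Let $D_L\in\cA_{[1-k,0]}$ and
$D_R\in\cA_{[1,k]}$ be projections whose kernels have dimensions $d_L$ and
$d_R$. For $\Psi\in\cJ_m\cap\cJ_B$, put $\Psi^\sharp=\Psi[A,B]$ with
\[
A=D_L-\sum_{1-k\le\max X\le0}\Psi(X),\qquad
B=D_R-\sum_{1\le\min X\le k}\Psi(X).
\]
Up to a constant, $W_k(H_R+B)W_k^*=D_R\boxplus H_R$, since both sides
implement the same dynamics. The same argument applies on the left. So
$\Psi(t)^\sharp$ has degeneracies $(d_L,d_R)$ for all $t$. This also shows
that every pair occurs.

{\it Step 3.} The endpoints of $\Psi(t)^\sharp$ differ from $\Phi_0$ and
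$\Phi_1$ by boundary terms, and have the same degeneracies. By
Lemma~\ref{lem:bd}, we obtain a continuous piecewise smooth path $\Xi(t)$ from
$\Phi_0$ to $\Phi_1$ in some $\cJ_{m'}\cap\cJ_B$, with constant degeneracies.

The state $\omega_\Phi$ is weak-$*$ continuous in $\Phi\in\cJ_{m'}\cap\cJ_B$,
because limits of ground states are ground states. By (R2),
\[
\omega_{\Phi'}(h_{\Phi'}-h_\Phi)\le e(\Phi')-e(\Phi)\le\omega_\Phi(h_{\Phi'}-h_\Phi).
\]
Hence $e$ is a $C^1$-function. We subtract $e(\Xi(t))$ from the one-site term
of $\Xi(t)$. The path remains piecewise $C^1$, its endpoints and degeneracies
are unchanged, and now $e(\Xi(t))=0$.

{\it Step 4.} Put $d=d_Ld_R$, $\kappa(t)=\mu_1(T_{\Xi(t)})$ and
$\mu_k(t,N)=\mu_k((H_{\Xi(t)})_{[1,N]})$. Apply Lemma~\ref{lem:conv} to
arbitrary sequences $t_j\to t$ and $N_j\to\infty$. By compactness of $[0,1]$,
we find that $\kappa$ is continuous, and that
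\[
\lim_{N\to\infty}\sup_t\max_{k\le d}|\mu_k(t,N)-\kappa(t)|=0,\qquad
\liminf_{N\to\infty}\inf_t\bigl(\mu_{d+1}(t,N)-\kappa(t)\bigr)>3\gamma
\]
for some $\gamma>0$. Choose a smooth function $\tilde\kappa$ within $\gamma/2$
of $\kappa$. Then Definition~\ref{def:II} holds with $a=\tilde\kappa-\gamma$
and $b=\tilde\kappa+\gamma$. \qed

\appendix
\section{Quasi-locality estimates}

The following facts are standard. The splitting of the range in the proof of
(3) is as in \cite{MKN}.

\begin{lem}\label{lem:app}
\begin{enumerate}
\item The maps $E_{[-r,r]}$ converge to the identity uniformly on bounded
subsets of $\cA^\infty$. Such subsets are relatively compact.
\item For $k\ge1$, $\|\delta_F(A)\|_{k,x}\le C_k\|F\|_{k+1}\|A\|_{k+1,x}$.
\item Let $\beta$ be the evolution, over a time interval of length $t$,
generated in finite volume by a continuous time-dependent Hamiltonian
$\sum_yF_y(s)$, where the densities $F(s)$ lie in a bounded set. Then
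\[
\|\beta(A)\|_{k,x}\le C(1+t)^{4k}\|A\|_{k,x},
\]
with $C$ depending only on $k$ and the bounded set. The bound passes to
infinite volume limits.
\item A uniformly quasi-local sequence of automorphisms has a subsequence
which converges pointwise in norm to an automorphism obeying the same bounds.
\end{enumerate}
\end{lem}

\begin{proof}
We take $x=0$, and use $\|A-E_XA\|\le2\operatorname{dist}(A,\cA_X)$.

(1) The map $E_{[-r,r]}$ has finite rank, and
$\|A-E_{[-r,r]}A\|_{k,0}\le2(1+r)^{-1}\|A\|_{k+1,0}$.

(2) We have $\|[F_y,A]\|\le C(1+|y|)^{-k-1}\|F\|_{k+1}\|A\|_{k+1,0}$. To
approximate $\delta_F(A)$ in $\cA_{[-r,r]}$, drop the terms with $|y|>r/2$. In
the other terms, truncate $F_y$ and $A$ at radius $r/2$. Each step costs at
most $C(1+r)^{-k}\|F\|_{k+1}\|A\|_{k+1,0}$.

(3) We bound $(1+r)^k\operatorname{dist}(\beta(A),\cA_{[-r,r]})$. For
$r\le(1+t)^4$ the trivial bound suffices. Otherwise, replace $A$ by
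$A'=E_{[-r/2,r/2]}A$, at a cost $C(1+r)^{-k}\|A\|_{k,0}$. Put
$R=\lceil r^{1/4}\rceil$, and let $\beta^R$ be the evolution generated by the
terms $F_y^R=E_{[y-R,y+R]}F_y$. Each of them overlaps at most $4R+1$ terms. So
for $r'\ge r$ the usual Lieb--Robinson iteration gives
\[
\operatorname{dist}(\beta^R(A'),\cA_{[-r',r']})
\le Cr\|A\|\sum_{j\ge r'/(4R)}\frac{(CRt)^j}{j!}=O(r'^{-\infty})\|A\|,
\]
because $Rt\le2r^{1/2}$. The same holds over subintervals of time. By
Duhamel's formula, $\|\beta(A')-\beta^R(A')\|$ is at most $t$ times the
supremum of $\sum_y\|[F_y-F_y^R,\beta^R(A')]\|$ over times and subintervals.
The terms with $|y|\le2r$ are $O(R^{-\infty})\|A\|$. The others are
$O(|y|^{-\infty})\|A\|$, by the last display. The total is
$O(r^{-\infty})\|A\|$.

(4) By (1) and a diagonal argument, a subsequence converges on a countable
dense subset of $\cA^{\rm loc}$, and so do the inverses. Both then converge on
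$\cA$, to mutually inverse homomorphisms. The bounds persist, since
$\|\cdot\|_{k,x}$ is lower semicontinuous in norm.
\end{proof}

\end{document}
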